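\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\Pol}{\mathcal P}
\newcommand{\WW}{\mathbf W}
\newcommand{\mult}{\operatorname{mult}}
\title[Sharp growth of M\"obius transformations]{Sharp growth of sets of M\"obius transformations over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $A$ be a finite subset of $\SL(F)$, where $F$ has characteristic
$p>0$, and suppose that $A$ preserves no set of one or two points of
$\PP^1(\overline F)$. We show that
\[
 \card{AAA}\gg_\varepsilon\min\{\card A^{3/2},p^3\}^{1-\varepsilon}.
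\]
The exponent $3/2$ is best possible. This determines the optimal
exponent in Helfgott's product theorem for $\SL(\F_p)$, where the
previous record was $21/20$. In characteristic zero the term $p^3$ is
absent. As a consequence, every connected Cayley graph of $\SL(\F_p)$
has diameter $O((\log p)^{2.71})$.
\end{abstract}
\maketitle

\section{Introduction}
Expansion estimates for sets such as $X+\lambda X^{-1}$ rest on the fact
that different pairs of M\"obius transformations rarely have the same
composition. Yao Zhi \cite{Zhi} made this quantitative for certain
two-parameter families and obtained
$\card{X+\lambda X^{-1}}\gg\card X^{10/9}$ for small sets. For an
arbitrary family $A\subset\SL(F)$, the underlying question concerns the
size of
\[
 A^3=\{xby:x,b,y\in A\}.
\]
Helfgott \cite{Helfgott} proved that a generating set of $\SL(\F_p)$
satisfies
\begin{equation}\label{eq:helfgott}
 \card{A^3}\gg\min\{\card A^{1+\delta},p^3\}
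\end{equation}
for some absolute $\delta>0$. Kowalski \cite{Kowalski} gave the first
explicit value, and Rudnev and Shkredov \cite[Theorem~2]{RS} reached
$\delta=1/20$ for symmetric sets. Chang \cite{Chang} treated
$\SL(\mathbb C)$, and product theorems for all finite simple groups of
Lie type were proved in \cite{BGT,PS}.

We find the optimal exponent. Below $p$ denotes the characteristic of
$F$, and is taken to be infinite when $F\supset\mathbb Q$.

\begin{theorem}\label{thm:main}
Let $A\subset\SL(F)$ be finite. Suppose that no set of one or two points
of $\PP^1(\overline F)$ is invariant under all elements of $A$. Then, for
every $\varepsilon>0$,
\begin{equation}\label{eq:main}
 \card{A^3}\gg_\varepsilon\min\{\card A^{3/2},p^3\}^{1-\varepsilon}.
\end{equation}
The implied constant depends only on $\varepsilon$.
\end{theorem}

No larger exponent can replace $3/2$. Let $g$ be a primitive root modulo
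$p$, and let $A$ consist of
$\pm\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and the
upper triangular elements of $\SL(\F_p)$ with diagonal $(g^i,g^{-i})$,
$\card i\le p^{1-\eta}$. This set is symmetric and generates the group.
It has $\card A\asymp p^{2-\eta}$, and the Bruhat decomposition gives
$\card{A^3}\ll p^{3-\eta}$. Sets of this kind were studied by Button and
Roney-Dougal \cite{BRD}; their smaller upper bound for $\delta$ concerns
the inequality with implied constant $1$. Quasirandomness alone makes
$A^3$ nearly fill $\SL(\F_p)$ only when $\card A\ge p^{7/3}$, whereas
\eqref{eq:main} gives $\card{A^3}=p^{3-o(1)}$ from the sharp threshold
$p^2$ on.

\begin{corollary}\label{cor:diam}
\textup{(i)} If $A$ generates $\SL(\F_p)$, every group element is a
product of $O((\log p/\log\card A)^{2.71})$ elements of $A$.

\textup{(ii)} If $X\subset\F_p$, $\card X\ge2$ and
$\lambda\in\F_p^\times$, every element of $\F_p$ has the form
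$a_1+\lambda/(a_2+\cdots+\lambda/a_m)$, evaluated on $\PP^1$, with
$a_i\in X$ and $m\ll(\log p/\log\card X)^{2.71}$.
\end{corollary}

The exponent obtained for (i) in \cite[Corollary~3]{RS} is about $5.13$.
Becker and Breuillard \cite{BB} prove uniform expansion, and hence
logarithmic diameter, outside a small exceptional set of primes.

Our starting point is Lewko's proof \cite{Lewko} of the
Szemer\'edi--Trotter theorem in arbitrary fields; see also Miao and Xie
\cite{MX}. We do not apply that theorem, but we take from its proof the
use of a generic direction and of polynomials with very unequal degrees.
Differentiating equations until their zero set becomes invariant is
familiar from zero estimates \cite{Philippon}. Section~2 gives short
proofs of variants of results of Chardin--Philippon \cite{CP} and Walsh
\cite{Walsh}, using Frobenius powers in the manner of Hochster and Huneke
\cite{HH}.

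Here is the idea of the proof. Put $Z=A\times A$ and $z=xby$. Let
$h_Z(b;D,e)$ be the dimension of the space of functions on $Z$ given by
polynomials of degree at most $D$ in $z$ and at most $e$ in $x$. For
$b\in A$ this is $O(\card{A^3}e^3)$. A large part of $A$ is cut out by
three polynomials whose degrees $d_1\le d_2\le d_3$ have product about
$\card A$. We move $b$ in turn to the generic point of a curve, of a
surface and of the group, with $D=\card A^{1/2}$ and $e$ close to
$D/d_3$, $D/d_2$ and $D/d_1$. At each stage a small value of $h_Z$ yields
a cover of $Z$ by varieties of small degree which depend only on $b^p$.
Since all degrees are below $p$, these behave as if they did not depend
on $b$. The outcome is
\[
 \card A^{2-o(1)}\le\card{A^3}\,\frac{D^3}{d_1d_2d_3},
\]
unless much of $A$ lies in one coset of a Borel subgroup. That case is
elementary.

Section~2 treats equations of finite sets. Section~3 estimates the
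degrees of the map $(x,y)\mapsto xby$ on subvarieties. Section~4
transfers bounds from points of $A$ to generic points. Section~5 deals
with Borel cosets, and Section~6 proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:diam}.

\section{Equations of finite sets and Hilbert functions}
Let $k$ be algebraically closed of characteristic $p>0$, and put $G=\SL$.
We argue with sequences. All objects, including $k$, depend on a
suppressed index along which a parameter $N$ tends to infinity, and we
assume $p\ge N^{1/2}$. Limits are taken along a fixed nonprincipal
ultrafilter. The finite sets and their equations have size and degree
$N^{O(1)}$. We write $a\lesssim a'$ for $a\le N^{o(1)}a'$, and
$a\approx a'$ if also $a'\lesssim a$. A subset $Z'\subset Z$ is
\emph{large} if $\card{Z'}\gtrsim\card Z$. An estimate proved for every
sequence of choices is uniform in those choices, as one sees by making
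the worst choice at each index.

Let $X$ be $G\subset\mathbb A^4$ or $G\times G\subset\mathbb A^8$, over a
field $K\supset k$. A degree $L$ is a number at least $1$ in the first
case, and a pair of such numbers, one for each factor, in the second. Let
$\Pol(L)$ be the space of polynomials of degree at most $L$, and let
$h_Z(L)$ be the dimension of its restriction to $Z\subset X$. For a
subvariety $W$, let $\deg_LW$ be its degree in the embedding given by
$\Pol(L)$. For a family $\WW$ of subvarieties, $\deg_L\WW$ is the sum of
these degrees.

We call $f_1,\dots,f_c$ \emph{equations} for a finite set $Z\subset X(K)$
if they vanish on $Z$ and their differentials on $X$ are independent at
each point of $Z$. Each $\zeta\in Z$ then lies on a unique component
$W_\zeta$ of their zero set. This component is geometrically irreducible,
is defined over $K$, and has dimension $\dim X-c$.

\begin{lemma}\label{lem:hilbert}
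Let $f_1,\dots,f_c\in\Pol(L)$ be equations for $Z$.
\begin{enumerate}
\item[(i)] Every geometrically irreducible $W$ has $h_W(L)\ll\deg_LW$.
\item[(ii)] If $\WW$ is a union of some of the $W_\zeta$, then
$h_{\WW}(8L)\ge\deg_L\WW$.
\item[(iii)] Suppose that $c=\dim X$ and that the $f_i$ have total
degrees at most $\delta_1\le\dots\le\delta_c$. Then every effective cycle
$W$ of dimension $w$, over any extension of $K$, satisfies
\[
 \sum_{\zeta\in Z}\mult_\zeta W\le\delta_{c-w+1}\cdots\delta_c\deg W.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the classical inequality $h_W(L)\le\deg_LW+\dim W$.

For (ii), cut $\WW$ by $\dim\WW$ general members of $\Pol(L)$. Together
with the $f_i$ and the determinant equations, they form a square system
with $\deg_L\WW$ nonsingular zeros on $\WW$. For such a zero $\xi$, write
the system as $M_\xi(u)(u-\xi)$, where $u$ is the vector of coordinates
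and the matrix $M_\xi$ has entries in $\Pol(L)$. Then
$\det M_\xi\in\Pol(8L)$ is nonzero at $\xi$ and vanishes at every other
zero.

For (iii), discard the components that miss $Z$. Near $Z$ the first
$c-w+1$ equations define a variety of dimension $w-1$, so a general
linear combination of them cuts $W$ properly. This multiplies the degree
by at most $\delta_{c-w+1}$ and does not lower the multiplicities on $Z$.
Now induct on $w$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $f_1,\dots,f_c\in\Pol(L)$ be equations for $Z$. Suppose that
$Q\in\Pol(L)$ vanishes on $Z$ but on none of the $W_\zeta$. Then, on a
large subset of $Z$, the $f_i$ can be extended by a further equation of
degree $O(L)$.
\end{lemma}
\begin{proof}
Put $w=\dim X-c$. The order of $Q|_{W_\zeta}$ at $\zeta$ is $N^{O(1)}$ by
B\'ezout's theorem. Passing to a large subset, we may assume that it
always lies in $[s,2s)$. Include the determinant equations among the
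$f_i$, let $q\ge s$ be a power of $p$, and put
\[
 g=\Bigl(\prod_if_i\Bigr)^{q-1}Q^{\lceil wq/s\rceil}.
\]
At $\zeta$, complete the $f_i$ to local parameters by $u_1,\dots,u_w$.
For an ideal $\mathfrak a$, let $\mathfrak a^{[q]}$ be the ideal
generated by the $q$th powers of its elements. Then
$g\in(f,u)^{[q]}$. On the other hand, $g$ contains a monomial
$(\prod f_i)^{q-1}u^\alpha$ with $\card\alpha<4wq$, so
$g\notin((f)+(u)^{4w})^{[q]}$.

The polynomial ring and its localizations are free over their subrings of
$q$th powers. A basis $(m_\alpha)$ consists of the monomials with
exponents below $q$, multiplied by a basis of $K/K^q$. Write
$g=\sum m_\alpha g_\alpha^q$. Then $g\in\mathfrak a^{[q]}$ if and only if
all $g_\alpha\in\mathfrak a$, and the $g_\alpha$ have degree $O(L)$.
Hence a general linear combination $Q'$ of them vanishes on $Z$ and has
order less than $4w$ on each $W_\zeta$ at $\zeta$. We may assume that
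this order has a constant value $s'$.

For general linear forms $\ell_j$, the Jacobian determinant of
$(f,\ell_1,\dots,\ell_{w-1},\,\cdot\,)$ is a derivation $\vartheta$ that
raises degrees by $O(L)$. It is tangent to each $W_\zeta$ and has a
general direction at $\zeta$. Since $p>s'$, the polynomial
$\vartheta^{s'-1}Q'$ is the required equation.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $Z$ have equations of degree $L$ that cannot be extended, on any
large subset, by an equation of degree $O(\lambda L)$, where
$\lambda\ge8$. After replacing $Z$ by a large subset independent of
$\lambda$, let $\WW$ be the family of the $W_\zeta$. Then for every large
$Z'\subset Z$:
\begin{enumerate}
\item[(i)] a member of $\Pol(\lambda L)$ that vanishes on $Z'$ vanishes
on $W_\zeta$ for all but $o(\card{Z'})$ points $\zeta\in Z'$;
\item[(ii)] $h_{Z'}(\mu L)\approx\deg_{\mu L}\WW$ for
$8\le\mu\le\lambda$.
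\end{enumerate}
\end{lemma}
\begin{proof}
By dyadic pigeonholing we may assume that $\card{Z\cap W}$ and $\deg_LW$
vary by at most a factor $2$ over $W\in\WW$. Part (i) is
Lemma~\ref{lem:extend}. Apply it to a general member of $\Pol(\mu L)$
vanishing on $Z'$. We find a large subfamily of $\WW$ on which all such
polynomials vanish, and (ii) follows from Lemma~\ref{lem:hilbert}.
\end{proof}

\begin{lemma}\label{lem:weights}
Every $N$-element subset of $G(k)$ has a large subset with three
equations $\phi_1,\phi_2,\phi_3$ of degrees at most $d_1\le d_2\le d_3$,
where $d_1d_2d_3\approx N$.
\end{lemma}
\begin{proof}
Choose the $\phi_i$ successively, on decreasing large subsets, so that
$\omega_i=\lim\log_N\deg\phi_i$ is minimal. A diagonal argument shows
that each infimum is attained. Minimality gives
$0=\omega_0\le\omega_1\le\omega_2\le\omega_3$. After three applications
of Lemma~\ref{lem:cover}, we have a large subset $A$ for which
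$\lim\log_Nh_A(N^\omega)$ has slope $3-i$ on $(\omega_i,\omega_{i+1})$,
for $i=0,1,2$. This function of $\omega$ is nondecreasing with values in
$[0,1]$, so $\omega_1+\omega_2+\omega_3\le1$. The reverse inequality is
Lemma~\ref{lem:hilbert}(iii) with $W=G$.
\end{proof}

\section{Degrees of the composition map}
Let $(x,y)$ be the coordinates on $G\times G$. For $b\in G(K)$ put
$z=xby$. We apply Section~2 in the coordinates $(z,x)$, and write
$h_Z(b;D,e)$ and $\deg_{D,e}W$ for the quantities attached to degree $D$
in $z$ and degree $e$ in $x$. The basic identity is
\begin{equation}\label{eq:move}
 x(1+\nu)by=(1+x\nu x^{-1})z.
\end{equation}
Since $x^{-1}$ is linear in $x$, it has the following consequence. Modulo
terms of order $e$ in the matrix $\nu$, a polynomial of degree $(D,e)$
for $(1+\nu)b$ is a combination of polynomials of degree $(D,3e)$ for
$b$, with coefficients that are polynomials in $\nu$.

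Let $W\subset G\times G$ be geometrically irreducible of dimension $w$.
On a suitable normal projective model of $W$, let $H_x,H_y,H_z$ be the
pullbacks of the hyperplane class under $x,y,z\colon W\to\PP(M_2)=\PP^3$.
As the determinants equal $1$, these are also the polar divisors of the
three matrices. Order divisor classes by effectivity; intersection
numbers of nef classes are monotone for this order. With $H=H_x+H_y$ we
have
\[
 H_z\le H,\qquad H_x\le H_z+H_y,\qquad H_y\le H_z+H_x.
\]
Put $a_j=a_j(b)=H_z^jH^{w-j}$. This sequence is nonincreasing,
$a_0\ge\deg W$ does not depend on $b$, and
$\deg_{D,e}W\asymp\sum_ja_jD^je^{w-j}$ for $e\le D$. Call $W$
\emph{$j$-wide at $b$} if $a_j(b)\gg a_0$. In that case, for
$e\le e'\le D$,
\begin{equation}\label{eq:wide}
 \deg_{D,e}W\gg D^je^{w-j}\deg W,\qquad
 \deg_{D,e'}W\ll(e'/e)^{w-j}\deg_{D,e}W.
\end{equation}
A \emph{Borel coset} is a surface $\{g\in G:gt=s\}$ with $s,t\in\PP^1$.
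Define $j_1$ and $j_2$ by the table
\[
\begin{array}{c|ccccccc}
 w&0&1&2&3&4&5&6\\ \hline
 j_1(w)&0&0&1&1&2&3&3\\
 j_2(w)&0&1&2&2&3&3&3
\end{array}
\]

\begin{lemma}\label{lem:generic}
Let $W$ and an irreducible curve $C\subset G$ be defined over an
algebraically closed field, and let $b$ be a generic point of $C$ over
that field. Then $W$ is $j_1(w)$-wide at $b$. If $C$ lies in no Borel
coset, then $W$ is $j_2(w)$-wide at $b$.
\end{lemma}
\begin{proof}
The cases $w=0$ and $w=6$ are trivial.

Suppose that $w=5$. Since the coordinate ring of $G\times G$ is
factorial, $W$ is defined by one polynomial $Q$, of minimal degree
$\delta$ say, and $a_0\ll\delta$. The leading form of $Q$ is nonzero on
the irreducible variety $\det x=\det y=0$. It can therefore vanish on the
divisor $xby=0$ of this variety for only finitely many $b$. For any other
$b$ and general $z$, the leading form in $x$ of $Q(x,b^{-1}x^{-1}z)$ has
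degree $\delta$ and is nonzero on $\det x=0$. Thus
$a_3\ge H_z^3H_x^2\gg\delta$.

Now let $1\le w\le4$. Take independent generic points $b_1,b_2$ of $C$,
and put $z_i=xb_iy$. The relation $(z_1z_2^{-1})x=x(b_1b_2^{-1})$ is a
linear system of rank two for $x$, because $b_1b_2^{-1}$ is not scalar.
Let $\tau$ be the ratio of two general linear forms in $x$. By Cramer's
rule, $x$ is proportional to a matrix of polynomials of bounded degree in
$z_1,z_2,\tau$. Hence
\[
 a_0\ll(H_{z_1}+H_{z_2}+H_\tau)^w,
\]
where $H_\tau$ is the polar divisor of $\tau$. Here $H_\tau\le H$ and
$H_\tau^2=0$. Every nonzero monomial thus contains one of the $H_{z_i}$
at least $(w-1)/2$ times. This proves the first assertion.

For the second, we first show that $a_j(b)=a_j(g)$ for generic $g\in G$.
Work on a normal model on which $x,y$ are morphisms to $\PP^3$ and the
equations $\det x=\det y=0$ define a Cartier divisor $E$. Near a point of
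$E$, up to invertible factors on both sides, $x$ and $y$ are
$\operatorname{diag}(1,\sigma)$ and $\operatorname{diag}(1,\sigma')$. The
entries of $xby$ then generate the ideal $(\sigma,\sigma',\ell_b)$, where
$\ell_b$ is the map $\operatorname{im}y\to\mathcal O_E^2/\ker x$ induced
by $b$. This is a section of a line bundle on $E$ that does not depend on
$b$. It vanishes at a given point exactly when $b$ lies in a certain
Borel coset, so it vanishes on no component of $E$. The base scheme of
$xby$ is therefore regularly embedded of codimension two, and its Segre
class in the Chow group of $E$ does not depend on $b$. This class
determines the $a_j$ \cite[Sections~4.1 and~4.4]{Fulton}, which proves
the claim. It also gives $a_1=a_0$, settling $w=1$.

Put $m_i=H_x^iH_y^{w-i}$ and $z=xgy$. We claim that
\begin{equation}\label{eq:mixed}
 a_2\ge m_i\quad(w=2,3;\ 0<i<w),\qquad a_3\ge m_2/4\quad(w=4).
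\end{equation}
Choose general row vectors $\alpha_i,\rho$ and column vectors $v_i,u$,
and impose $\alpha_1zv_1=\alpha_2zv_2=0$ on $W$. If $w=3$, add a general
linear equation in $x$ or in $y$. If $w=4$, prescribe general values of
$\alpha_3zv_3$ and $\alpha_3xu$. The number of isolated solutions, with
multiplicity, is at most $a_2$ for $w\le3$ and at most $a_3$ for $w=4$.
It can only drop when $g$ is specialized in $M_2$ to $u\rho$. After this
specialization there are isolated solutions with
$\alpha_1xu=\rho yv_2=0$. For $w\le3$ there are $m_i$ of them, because
these hyperplanes move without base points. For $w=4$ they are the points
of $W$ at which $x$ and $y$ lie on two general lines of the quadric
$\overline G\subset\PP^4$. Kleiman's theorem on general translates
\cite{Kleiman} shows that there are $m_2/4$ of these. This proves
\eqref{eq:mixed}.

We are done unless the right sides of \eqref{eq:mixed} are at most
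$\epsilon a_0$, for a small constant $\epsilon$. The
Khovanskii--Teissier inequalities \cite[Section~1.6]{Laz} give
$m_i\ge\min(m_j,m_l)$ for $j<i<l$. If $w\le3$, we may then suppose by
symmetry that $H_yH^{w-1}\ll\epsilon a_0$, and
\[
 a_0\ll H_x^w\le(H_z+H_y)^w\le a_2+O(\epsilon a_0).
\]
If $w=4$, then $m_0=m_4=0$, and we may suppose that
$H_y^2H^2\ll\epsilon a_0$. In that case
$a_0\ll H_x^3H_y\le(H_z+H_y)^3H_y\le a_3+O(\epsilon a_0)$.
\end{proof}

The varieties that arise later may depend on $b^p$. The next lemma shows
that this is harmless when their equations have small degree.

\begin{lemma}\label{lem:frobenius}
Let $V\subset G$ be an irreducible $k$-variety of positive dimension,
with generic point $b$ and function field $K$. Let $W=W_\zeta$ be a
component for equations of degree $o(p)$. Suppose that, in the
coordinates $(x,y)$, the variety $W$ is defined over $K^p$.
\begin{enumerate}
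\item[(i)] The variety $W$ is $j_1(w)$-wide at $b$.
\item[(ii)] If $V=G$, or if $V$ is a surface of degree $o(p)$ other than
a Borel coset, then $W$ is $j_2(w)$-wide at $b$.
\item[(iii)] If $V$ is a Borel coset, $\beta\in V(k)$ and $D=o(p)$, then
\[
 h_W(\beta;D,e)\le2h_W(b;D,e).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The number $h_W(g;D,e)$ is the rank of a matrix $\Phi_{D,e}(g)$ whose
entries are polynomials in $g$ over $K^p$ of degree at most $D$. Let
$\gamma(t)$ be a smooth formal arc in $V_{\overline K}$ with
$\gamma(0)=b$. It defines a homomorphism $K\to\overline K[t]/(t^p)$ that
is the identity on $K^p$. Apply this homomorphism to a rank factorization
of $\Phi_{D,e}(b)$. We see that, modulo $t^p$, the matrix
$\Phi_{D,e}(\gamma(t))$ factors through a free module of rank
$h_W(b;D,e)$.

For (iii), choose a minor of size $R=h_W(\beta;D,e)$ that is nonzero at
$\beta$. Its multiplicity on $V$ at $b$ is at least
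$p(R-h_W(b;D,e))$, and at most $2RD$ because $\deg V=2$. The assertion
follows.

For (i) and (ii), let $m$ be a large constant and put $r=(4m)^3$. Extend
$t$ to a local parameter on $G$, and put $\nu=g\gamma(t)^{-1}-1$. The
entries of $\nu$ generate the ideal of the arc, so
$\mathfrak a=(t^r,\nu)$ has multiplicity $r$. Blow up $\overline G$ along
$\mathfrak a$, with exceptional divisor $E$ and hyperplane class $H_0$.
Since $(2mH_0-E)^3=16m^3-r<0$, the class $2mH_0-E$ is not nef
\cite[Theorem~1.4.9]{Laz}. It is positive on curves inside $E$. Hence
there is an irreducible curve $C\subset G_{\overline K}$ whose strict
transform satisfies
\begin{equation}\label{eq:seshadri}
 E\cdot C>2m\deg C.
\end{equation}

Let $b'$ be a generic point of $C$ over $\overline K$. Take $e=o(p)$ to
be eight times the largest total degree of the equations in $(x,y)$, or
$e=8$ if there are none, and put $D=me$. Write $R=h_W(b';D,e)$ and
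$h=h_W(b;D,3e)$. By \eqref{eq:move} and the first paragraph,
$\Phi_{D,e}(g)$ factors through rank $h$ modulo
$(t^p)+(\nu)^e\subset\mathfrak a^e$. If $R>h$, its minors of size $R$
therefore lie in $\mathfrak a^{e(R-h)}$. One of them is nonzero on $C$,
so \eqref{eq:seshadri} gives $2me(R-h)\le RD$. Thus $R\le2h$. If $W$ is
$j$-wide at $b'$, Lemma~\ref{lem:hilbert} now gives
\[
 a_0m^je^w\ll R\le2h\ll\bigl(a_0m^{j-1}+a_j(b)m^w\bigr)e^w.
\]
For large $m$ it follows that $W$ is $j$-wide at $b$. With
Lemma~\ref{lem:generic}, this proves (i).

For (ii), choose $\gamma$ so that the linear equation of every Borel
coset has order at most $2$ along it. This is possible for the following
reasons. A tangent vector is tangent to at most two Borel cosets. The
second-order term of $\gamma$ can be adjusted to avoid those not tangent
to $V$. Finally, a surface in $\PP^3$ of degree less than $p$ whose second
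fundamental form vanishes at the generic point is a plane. With this
choice, $\mathfrak a$ restricts on every Borel coset through $b$ to an
ideal containing the square of the maximal ideal. A curve in such a coset
has $E\cdot C\le2\deg C$. So our curve lies in none, and
Lemma~\ref{lem:generic} applies again.
\end{proof}

\section{Transfer to generic points}
Fix a set $A$ with $\card A\approx N$ and with equations
$\phi_1,\phi_2,\phi_3$ as in Lemma~\ref{lem:weights}. Put $Z=A\times A$.
Let $i\in\{1,2,3\}$, let $V$ be a component of
$\{\phi_1=\dots=\phi_{i-1}=0\}\subset G$, and let $B\subset A\cap V$. We
say that $(V,B)$ is \emph{rich at level $i$} if
\[
 \card B\gtrsim d_i\cdots d_3\deg V.
\]
In that case, if a polynomial $\Delta$ is nonzero on $V$,
Lemma~\ref{lem:hilbert}(iii) applied to its divisor gives
\begin{equation}\label{eq:rich}
 \sum_{\beta\in B}\mult_\beta(\Delta|_V)\lesssim\card B\deg\Delta/d_i.
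\end{equation}
Throughout this section $(V,B)$ is rich at level $i$, $b$ is the generic
point of $V$, $K=k(V)$, and $\eta>0$ is a small constant.

\begin{lemma}\label{lem:transfer}
Let $D/e\le N^{-\eta}d_i$ and $Z'\subset Z$. Suppose that every large
$Z''\subset Z'$ has $h_{Z''}(b;D,e)\gtrsim R$. If sets
$Z_\beta\subset Z'$ satisfy
$\sum_{\beta\in B}\card{Z_\beta}\gtrsim\card B\card{Z'}$, then
\[
 \max_{\beta\in B}h_{Z_\beta}(\beta;D,3e)\gtrsim R.
\]
\end{lemma}
\begin{proof}
Denote the maximum by $h$. The points of $Z'$ that lie in at least half
the average number of the sets $Z_\beta$ form a large subset. We can
therefore choose a set $Z_0$ of $r\gtrsim R$ such points, and $r$
monomials $\psi_l$ of degree at most $(D,e)$, for which
\[
 \Delta(g)=\det\bigl(\psi_l(xgy,x)\bigr)_{(x,y)\in Z_0,\ l\le r}
\]
is nonzero on $V$. Put $g=(1+\nu)\beta$. By \eqref{eq:move}, constant row
operations make all but at most $h$ of the rows indexed by
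$Z_0\cap Z_\beta$ vanish to order $e$ in $\nu$. Hence
$\mult_\beta\Delta\ge e(\card{Z_0\cap Z_\beta}-h)$. The average of
$\card{Z_0\cap Z_\beta}$ is $\gtrsim r$, and $\deg\Delta\le rD$. So
\eqref{eq:rich} gives $h\ge N^{-o(1)}r-N^{-\eta+o(1)}r$.
\end{proof}

\begin{proposition}\label{prop:cover}
Put $D=N^{1/2}$ and $e=N^\eta D/d_i$, and assume $e\ge N^{8\eta}$.
Suppose that for each $\beta\in B$ there is a large $Z_\beta\subset Z$
with $h_{Z_\beta}(\beta;D,e)\le R$. Then some large $Z'\subset Z$ has
equations over $K$ of degree $o(p)$ whose components $W_\zeta$ are
defined over $K^p$. At $b$, their family $\WW$ satisfies
\begin{equation}\label{eq:cover}
 \deg_{D,e}\WW\le N^{50\eta}R.
\end{equation}
Moreover, for some $M=\sigma(D,e)$ with $N^{-8\eta}\le\sigma\le N^{-\eta}$,
every large $Z''\subset Z'$ has $h_{Z''}(b;M)\approx\deg_M\WW$.
\end{proposition}
\begin{proof}
Restrict to the large set of points that lie in at least half the average
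number of the $Z_\beta$. For $1\le m\le8$, let $c(m)$ be the largest
number of equations of degree $N^{-m\eta}(D,e)$ possessed by a large
subset. This function is monotone with values in $\{0,\dots,6\}$, so
$c(m)=c(m+1)$ for some $m$. Apply Lemma~\ref{lem:cover} to a subset with
$c(m+1)$ equations $f_l$ of degree $L=N^{-(m+1)\eta}(D,e)$, taking
$\lambda=N^{\eta/2}$. This gives the last assertion with $M=8L$.

Let $\partial$ be a derivation of $K/k$, acting on the coefficients of
polynomials in $(x,y)$. Since $\partial z=x(\partial b)b^{-1}x^{-1}z$, it
raises the degree $L$ by at most $(0,2)$. The $\partial f_l$ vanish on
our set, because its points are defined over $k$. By
Lemma~\ref{lem:cover}(i), after discarding components with $o(1)$ of the
points, they vanish on every $W\in\WW$, for all $\partial$. Call the
remaining set $Z'$. The $f_l$ generate the ideal of $W$ at its generic
point, so this ideal is stable under every $\partial$. A basis in reduced
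echelon form then has coefficients killed by every $\partial$, that is,
coefficients in $K^p$.

Finally, Lemma~\ref{lem:transfer}, applied in degree $M$ to the sets
$Z'\cap Z_\beta$, gives $\deg_M\WW\lesssim R$. Since
$\deg_{D,e}\WW\ll\sigma^{-6}\deg_M\WW$, this proves \eqref{eq:cover}.
\end{proof}

\section{Borel cosets}
For $s\in\PP^1$, let $U_s$ be the unipotent subgroup that fixes $s$.

\begin{lemma}\label{lem:concentrated}
Suppose that $A\subset G(k)$ preserves no set of one or two points, and
that a Borel coset contains $m$ elements of $A$. Then
$\card{A^3}\gg m^{3/2}$.
\end{lemma}
\begin{proof}
Suppose first that a coset $hT$ of a maximal torus, with $h\in A$,
contains $r>4$ elements of $A$. We claim that $ah$ lies outside the
normalizer $N_G(T)$ for some $a\in A$. Otherwise $h^2\in N_G(T)$, and
$h\tau h^{-1}\in N_G(T)$ for some $\tau\in T$ with $\tau^2\ne\pm1$. This
forces $h\in N_G(T)$, and then $A\subset N_G(T)$, which is excluded. For
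such an $a$, the map $(\tau,\tau')\mapsto\tau ah\tau'$ is at most
two-to-one, so $\card{A^3}\ge r^2/2$.

Now let $A_1=\{g\in A:gt=s\}$ have $m$ elements. If $as=t$ for all
$a\in A$, then $s\ne t$ and $A_1$ lies in a torus coset. Otherwise fix
$a$ with $as\ne t$, and put
\[
 S_1=\{g(as):g\in A_1\},\qquad S_2=\{g^{-1}(a^{-1}t):g\in A_1\}.
\]
For $x,y\in A_1$ we have $(xay)t=x(as)$ and
$(xay)^{-1}s=y^{-1}(a^{-1}t)$. Hence
$\card{A^3}\ge m\max(\card{S_1},\card{S_2})$. An element $g\in A_1$ is
determined up to sign by its images in $S_1$ and $S_2$, unless
$g(as)=a^{-1}t$. The exceptions lie in a torus coset. So either
$\card{S_1}\card{S_2}\ge m/4$, or the first paragraph applies with
$r\ge m/2$.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $\mathcal C$ be a family of irreducible curves in $G$ such that no
product $C_1C_2C_3$ with $C_i\in\mathcal C$ is dense. Then three Borel
cosets cover all curves of $\mathcal C$.
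\end{lemma}
\begin{proof}
For $C\in\mathcal C$ we have $\dim C^{m+1}=\dim C^m$ with $m=1$ or $2$.
Then $Y=\overline{C^m}$ satisfies $Yc=\overline{C^{m+1}}=cY$ for all
$c\in C$. Let $S$ be the identity component of the right stabilizer of
$Y$. It follows that $c$ normalizes $S$ and that $C\subset Sc$. So either
$C$ is a coset of a one-dimensional group that it normalizes, or $C$ lies
in the Borel subgroup $\overline{C^2}$. Call these the first and second
types.

Suppose that all curves are of the second type. For $C,C'\in\mathcal C$,
the curve $C'$ lies in one left coset and one right coset of
$\overline{C^2}$. If $\overline{C^2}\ne\overline{C'^2}$, this makes $C'$
a left and right coset of the torus $\overline{C^2}\cap\overline{C'^2}$,
hence of the first type. So all curves lie in one Borel subgroup.

Otherwise fix $C=Sc$ of the first type, and let $\xi$ span the Lie
algebra of $S$. If $C'$ is of the second type, then
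$S\subset\overline{C'^2}$, since $C'^2C$ is not dense. If $C'$ is of the
first type, then in a suitable basis it is the diagonal torus, the set of
antidiagonal elements, or an upper triangular coset of $U_\infty$. As
$SC'S$ is not dense, the $S$-bi-invariant function
$\operatorname{tr}(\xi g\xi g^{-1})$ is constant on $C'$. In the three
cases this gives $\xi_{12}\xi_{21}=0$, $\xi_{12}=\xi_{21}=0$ and
$\xi_{21}=0$. Hence every $C'$ lies in $N_G(S)$ or in one of the at most
two Borel subgroups containing $S$.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $V=\{g:gt=s\}$, and let $b$ and $W$ be as in
Lemma~\ref{lem:frobenius}, with $w\in\{3,4\}$. Let $\Psi$ be a polynomial
of degree less than $p$ that is nonzero on $G$. Suppose that
$\Psi(x\beta y)$ vanishes on $W$ for all $\beta$ in a nonempty set
$B\subset V(k)$, and that every curve of bounded degree contains
$o(\card B)$ points of $B$. Then one of the following holds:
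\begin{enumerate}
\item[(i)] $w=3$ and $W$ is $2$-wide at $b$;
\item[(ii)] for all but $o(\card B)$ elements $\beta\in B$, the
polynomial $\Psi$ vanishes on every line $xU_s\beta y$ with $(x,y)\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
After translating $x$ and $y$, we may assume that $V$ is the upper
triangular group. Identify a derivation $\vartheta$ of $\overline K(W)$
over $\overline K$ with the pair $(\xi,\chi)$ of traceless matrices given
by $\vartheta x=x\xi$ and $\vartheta y=\chi y$. These pairs form a space
$T$ of dimension $w$, and
$\vartheta(x\beta y)=x(\xi\beta+\beta\chi)y$. Let $\Lambda$ be the
three-dimensional space of upper triangular pairs with
$\xi_{11}=-\chi_{11}$.

Suppose that $0\ne\vartheta\in T\cap\Lambda$. Put
$z'=x\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)y$. Then
$\vartheta z'=2\xi_{11}z'$ and
\[
 \vartheta(x\beta y)=\kappa z',\qquad
 \kappa=2\xi_{11}\beta_{12}+\xi_{12}\beta_{22}+\chi_{12}\beta_{11}.
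\]
Here $\kappa\ne0$ for all but $o(\card B)$ elements $\beta\in B$. Writing
$\Psi(x\beta y+\tau z')=\sum_j\Psi_j\tau^j$, we get
\[
 \vartheta\Psi_j=(j+1)\kappa\Psi_{j+1}+2j\xi_{11}\Psi_j.
\]
Since $\Psi_0=0$ and $\deg\Psi<p$, all $\Psi_j$ vanish on $W$. This is
(ii).

Now suppose that $T\cap\Lambda=0$, so that $w=3$. For $\beta\in B$ the
map $x\beta y$ is not dominant on $W$, so some nonzero $(\xi,\chi)\in T$
satisfies $\xi\beta+\beta\chi=0$. This is a condition of bounded degree
on $\beta$, and hence holds on all of $V$. A given pair works for at most
one $\pm\beta$: otherwise $\xi$ commutes with a nonscalar upper
triangular matrix, and the pair lies in $\Lambda$. These pairs are
therefore dense in $T$, and $\det\xi=\det\chi$ throughout $T$.

Put $\mathbf x=(x,y)$, and let $\vartheta_1,\vartheta_2,\vartheta_3$ be
coordinate derivations at a general point of $W$. We have shown that
$\mathbf x$ and the $\vartheta_i\mathbf x$ span a maximal isotropic
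subspace $I$ for the quadratic form $\det x-\det y$. The expression
$\langle\vartheta_i\vartheta_j\mathbf x,\vartheta_l\mathbf x\rangle$ is
symmetric in $i,j$ and skew in $j,l$, so it vanishes. Also
$\langle\vartheta_i\vartheta_j\mathbf x,\mathbf x\rangle=0$. Thus
$I=I^\perp$ is stable under differentiation. At the chosen point, $W$
therefore agrees to order $p$ with the quadric $\det x=1$ in the value of
$I$ there. The equations of $W$ have degree $o(p)$, so $W$ is a component
of that quadric, and $a_0\ll1$. Finally, the three-dimensional space
$\{\xi b+b\chi=0\}$ meets $\Lambda$ in a plane, and hence meets $T$ in at
most a line. So $xby$ has image of dimension at least $2$ on $W$, and
$a_2(b)\ge1$. This is (i).
\end{proof}

\section{Concentration and proof of the growth theorem}

\begin{proposition}\label{prop:main}
Fix $\theta>0$. If $A\subset G(k)$ has $N\le p^2$ elements and
$\card{A^3}\le N^{3/2-3\theta}$, then some Borel coset contains a large
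subset of $A$.
\end{proposition}
\begin{proof}
Suppose instead that, for some constant $\gamma>0$, each Borel coset
contains at most $N^{1-3\gamma}$ points of $A$. Replace $A$ by the subset
given by Lemma~\ref{lem:weights}, and put $\omega_i=\lim\log_Nd_i$ and
$P=N^{3/2-3\theta}$. By a dimension count, some polynomial $\Psi$ of
degree $d\ll N^{1/2-\theta}$ vanishes on $A^3$ but not on $G$.

Suppose that $\omega_3>1/2-\theta$. Then most of $A$ lies on components
$C$ of the curve $\phi_1=\phi_2=0$ with $\card{A\cap C}>d\deg C$.
B\'ezout's theorem, applied in each variable in turn, shows that $\Psi$
vanishes on every product of three such components. This contradicts
Lemma~\ref{lem:curves}. Since $\omega_1+\omega_2+\omega_3=1$, we conclude
that
\[
 2\theta\le\omega_1\le\omega_2\le\omega_3\le1/2-\theta.
\]

Let $\eta$ be a sufficiently small multiple of $\theta$, and put
\[
 D=N^{1/2},\qquad e_i=N^\eta D/d_i.
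\]
Then $N^{8\eta}\le e_3\le e_2\le e_1\le D$. Let $\mathsf R(e,R)$ be the
following statement: for every $\beta$ in a large set $B\subset A$, there
is a large $Z_\beta\subset Z=A\times A$ with
\[
 h_{Z_\beta}(\beta;D,e)\le N^{O(\eta)}R.
\]
As $x\beta y$ takes at most $P$ values on $Z$, the statement
$\mathsf R(e_3,Pe_3^3)$ holds.

Given $\mathsf R(e_i,R)$, partition $B$ among the components $V$ of
$\{\phi_1=\dots=\phi_{i-1}=0\}$. Their total degree is at most
$2d_1\cdots d_{i-1}$. After discarding at most half of $B$, every
remaining pair $(V,B\cap V)$ is thus rich at level $i$. For each such
$V$, Proposition~\ref{prop:cover} gives a large set $Z'$ and a family
$\WW$ of varieties of a common dimension $w$ with
$\deg_{D,e_i}\WW\le N^{O(\eta)}R$. Ranks can only drop under
specialization, so
\begin{equation}\label{eq:back}
 h_{Z'}(\beta;D,e)\le h_{Z'}(b;D,e)\ll\deg_{D,e}\WW
 \qquad(\beta\in V(k),\ e\ge1).
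\end{equation}
Also $Z$ has six equations, of degrees at most
$d_1,d_1,d_2,d_2,d_3,d_3$. If $\Pi_w$ is the product of the $w$ largest
of these numbers, Lemma~\ref{lem:hilbert}(iii) gives
\begin{equation}\label{eq:points}
 N^2\lesssim\Pi_w\sum_{W\in\WW}\deg W.
\end{equation}

\emph{Curves.} Take $i=3$ and $R=Pe_3^3$. We cannot have $w=6$, because
$P=N^{-3\theta}D^3$. So $w-j_1(w)\le2$. By
Lemma~\ref{lem:frobenius}(i), \eqref{eq:wide} and \eqref{eq:back}, we
obtain $\mathsf R(e_2,Pe_3e_2^2)$.

\emph{Surfaces.} Call $s\in\PP^1$ exceptional if $\phi_1$ vanishes on
$xU_s$ for at least $N^{1-\gamma}$ points $x\in A$. Define exceptional
$t$ in the same way, using the lines $U_ty$. Since $d\phi_1\ne0$ on $A$,
each point is counted for at most two values of $s$ and two of $t$. The
cosets $\{gt=s\}$ with both $s$ and $t$ exceptional thus contain
$O(N^{1-\gamma})$ points of $A$. Remove these from $B$ at the outset.

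Now take $i=2$ and $R=Pe_3e_2^2$. Again $w\ne6$. If $w=5$, then
Lemma~\ref{lem:frobenius}(i), \eqref{eq:wide} and \eqref{eq:points} give
$\deg_{D,e_2}\WW\gtrsim d_1D^3e_2^2$. This is impossible, since
$\omega_1+\omega_3\ge1/2$ implies $e_3\lesssim N^\eta d_1$. So $w\le4$.
We claim that a large part of $Z'$ lies on components that are $j$-wide
at $b$ for some $j\ge w-1$. By Lemma~\ref{lem:frobenius}, this is clear
unless $V=\{gt=s\}$ is a Borel coset and $w\in\{3,4\}$.

In that case, let $M=(D',e')$ be as in Proposition~\ref{prop:cover}, and
let $\beta\in B\cap V$. If $\Psi(x\beta y)$ is nonzero on $W\in\WW$, then
multiplication by it is injective on functions on $W$. For every
$D''\ge D'$ we therefore have
\[
 h_{Z'\cap W}(\beta;D',3e')\le h_W(\beta;D''+d,3e')-h_W(\beta;D'',3e').
\]
Average over $D''=D',D'+d,\dots$ up to $2D'$, and apply
Lemma~\ref{lem:frobenius}(iii). The left side is then
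$O((d/D')\deg_MW)$, and $d/D'\ll N^{8\eta-\theta}$. Sum over these $W$.
By Lemma~\ref{lem:transfer}, the pairs $(\beta,\zeta)$ for which
$\Psi(x\beta y)$ is nonzero on $W_\zeta$ do not form a large set. After
discarding $o(\card{Z'})$ points, we may assume that on each $W$ the
function $\Psi(x\beta y)$ vanishes for at least half of the
$\beta\in B\cap V$.

A curve of bounded degree contains $O(d_3)$ points of $A$, while
$\card{B\cap V}\gtrsim d_2d_3$. So Lemma~\ref{lem:lines} applies. If the
claim fails, there are $\beta$ and a large set $Z''\subset Z$ such that
$\Psi$ vanishes on $xU_s\beta y$ for all $(x,y)\in Z''$. One of $s,t$ is
not exceptional. By symmetry let it be $s$; we may then assume that
$\phi_1$ vanishes on none of the corresponding lines $xU_s$.

The lines in $G$ are the sets $\{g:gv=v'\}$, parametrized by the points
$(v':v)\in\PP^3$ with $v,v'\ne0$. In $\PP(M_2)$ they become lines tangent
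to the quadric $\det=0$, with Pl\"ucker coordinates $(v'^2:v^2)$. The
tangent lines in a plane form a conic. The lines on an irreducible
surface of degree $1<m<p$ in $\PP^3$ form $O(m^2)$ points and curves of
total degree $O(m)$ in the Grassmannian. This follows from the
Monge--Salmon--Cayley theorem and the structure of ruled surfaces; see
\cite{Kollar}, which covers positive characteristic. Hence the parameters
of the lines on $\Psi=0$ are covered by $O(d^2)$ points and by curves of
total degree $O(d)$.

If the vector $v$ spans $t$, the line $xU_s\beta y$ has parameter
$(x\beta v:y^{-1}v)$. A given parameter confines $y$ to a Borel coset,
and then $x$ to a coset of $U_s$. It thus accounts for
$O(d_2d_3\cdot d_1)$ points of $Z''$. The preimage of the curves in
$G\times G$ is four-dimensional, has degree $O(d)$, and is invariant
under $x\mapsto xU_s$. Its components that meet $Z''$ are therefore cut
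properly by $\phi_1(x)=0$. By Lemma~\ref{lem:hilbert}(iii), they contain
$O(dd_1\cdot d_2d_3^2)$ points of $Z''$. Altogether
\[
 \card{Z''}\lesssim N(d^2+dd_3)\lesssim N^{2-2\theta}.
\]
This contradiction proves the claim. Keeping only the components in the
claim, and using \eqref{eq:wide} and \eqref{eq:back}, we obtain
$\mathsf R(e_1,Pe_1e_2e_3)$.

\emph{The whole group.} Take $i=1$, so that $V=G$. By
Lemma~\ref{lem:frobenius}(ii), each $W$ is $j$-wide with $j=j_2(w)$. The
following table compares the exponents of $N$, omitting nonnegative
multiples of $\eta$ in the last row:
\[
\begin{array}{c|ccccccc}
 w&0&1&2&3&4&5&6\\ \hline
 \Pi_w&0&\omega_3&2\omega_3&1+\omega_3-\omega_1&2-2\omega_1&2-\omega_1&2\\
 D^je_1^{w-j}&0&\frac12&1&\frac32-\omega_1&2-\omega_1&\frac52-2\omega_1&3-3\omega_1
\end{array}
\]
Since $\omega_3\le1/2$ and $\omega_1\le1/3$, we have
$\Pi_w\lesssim D^je_1^{w-j}$ in every case. Now \eqref{eq:points} and
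\eqref{eq:wide} give
\[
 N^2\lesssim\deg_{D,e_1}\WW\le N^{O(\eta)}Pe_1e_2e_3
 \le N^{2-3\theta+O(\eta)}.
\]
For small $\eta$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $F$ is algebraically closed and $\varepsilon<1$.
Suppose that \eqref{eq:main} fails in positive characteristic. Then there
is a sequence of admissible sets for which $N=\min\{\card A,p^2\}$ tends
to infinity and $\card{A^3}\le N^{3(1-\varepsilon)/2}$. Apply
Proposition~\ref{prop:main} to an $N$-element subset of $A$. Some Borel
coset then contains $N^{1-o(1)}$ elements of $A$, and
Lemma~\ref{lem:concentrated} gives $\card{A^3}\ge N^{3/2-o(1)}$, a
contradiction.

For fixed $\card A$ and a fixed implied constant, the assertion without
the term $p^3$ is a first-order sentence about algebraically closed
fields. It holds in all large characteristics, and hence in
characteristic zero.
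\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
We may assume that $p$ is large and $1\in A$. The powers of $A$ increase
strictly until they fill the group, so we may also assume that $\card A$
exceeds any fixed constant. Iterating Theorem~\ref{thm:main} then gives
\[
 \card{A^{3^r}}\ge\min\{\card A^{(3/2-\varepsilon)^r},p^{2.9}\}.
\]
A subset of $\SL(\F_p)$ with at least $2\card{\SL(\F_p)}^{8/9}$ elements
has cube equal to the whole group; see \cite[Section~2]{RS}. Since
$\log3/\log(3/2)<2.71$, this proves (i).

For (ii), put
$g_a=\left(\begin{smallmatrix}a&\lambda\\1&0\end{smallmatrix}\right)$.
The $\card X^2$ matrices $\lambda^{-1}g_ag_{a'}$, with $a,a'\in X$, are
distinct and lie in $\SL(\F_p)$. The group they generate contains
$g_ag_{a'}^{-1}$ and $g_a^{-1}g_{a'}$. For $a\ne a'$ these are nontrivial
upper and lower unipotent matrices, so this group is $\SL(\F_p)$. Apply
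(i) to an element that sends $\infty$ to the prescribed residue.
\end{proof}

\end{document}
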